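\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\R}{{\mathbb R}}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cB}{{\mathcal B}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\cG}{{\mathcal G}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\cK}{{\mathcal K}}
\newcommand{\cM}{{\mathcal M}}
\newcommand{\cN}{{\mathcal N}}
\newcommand{\cP}{{\mathcal P}}
\newcommand{\cR}{{\mathcal R}}
\newcommand{\cS}{{\mathcal S}}
\newcommand{\cT}{{\mathcal T}}
\newcommand{\cV}{{\mathcal V}}
\newcommand{\cX}{{\mathcal X}}
\newcommand{\cY}{{\mathcal Y}}
\newcommand{\cZ}{{\mathcal Z}}
\newcommand{\fg}{{\mathfrak g}}
\newcommand{\vt}{\vartheta}
\newcommand{\ve}{\varepsilon}
\newcommand{\ext}{{\rm ext}}
\newcommand{\skp}[1]{\langle#1\rangle}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
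\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title[Asymptotic Stability of the Hedgehog]{Asymptotic Stability of the Hedgehog\\ for Wave Maps into the Two-Sphere}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study wave maps from $\R^{1+3}$ to $S^2$ near the singular solution $x/|x|$, the global monopole of the $O(3)$ sigma model. No symmetry is assumed. We prove that every small perturbation with compact support away from the origin gives rise to a global weak solution which conserves energy and momentum locally and is singular on a single timelike curve.

The singular point is set in motion by the incoming radiation and then comes to rest. The solution converges uniformly to a translate of $x/|x|$, and we compute the translation to first order.
\end{abstract}
\maketitle

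\section{Introduction}
Wave maps from Minkowski space $\R^{1+3}$ to the unit sphere $S^2\subset\R^3$ are the classical fields of the $O(3)$ sigma model. With coordinates $(x^0,x)$, the metric $\eta$ of signature $(-+++)$ and $\Box=\partial^\alpha\partial_\alpha$, the Cauchy problem reads
\begin{align}
\Box u+(\partial^\alpha u\cdot\partial_\alpha u)\,u&=0,\qquad x^0>0,\label{WM}\\
(u,\partial_0u)|_{x^0=0}&=(u_0,u_1).\label{data}
\end{align}
The hedgehog $x/|x|$ is a static weak solution. Its singularity has degree one and cannot be removed by a small deformation. In cosmology it is known as the global monopole \cite{BV}.

The stability of this solution has been disputed since 1989. One can compose it with a different M\"obius transformation on each sphere $|x|={\rm const}$ without changing the angular part of the energy. Goldhaber \cite{Go} concluded from this that the monopole collapses to a string. Rhie and Bennett \cite{RB} and Perivolaropoulos \cite{Pe} answered that such a deformation pulls on the core and merely translates it. Ach\'ucarro and Urrestilla \cite{AU} then showed, in the model with a core of finite size, that the linearized equation has no growing normalizable modes with axial symmetry.

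On the mathematical side, global weak wave maps were constructed by Shatah \cite{Sh}. Widmayer \cite{Wi} used harmonic maps with a point singularity to show that they are not unique. Static maps with such singularities are studied in \cite{BCL,GL}. The recent stability theorems for large supercritical wave maps, see \cite{DM,BD}, concern solutions which are smooth in the region under consideration. We know of no nonlinear stability result for the hedgehog, even under axial symmetry, and of no construction of solutions in which its singular point responds to radiation.

Equation \eqref{WM} alone does not determine how the singular point moves; see Remark \ref{LW}. We call a weak solution $u\in H^1_{loc}$ {\em conservative} if its stress-energy tensor
$$T_{\alpha\beta}=\partial_\alpha u\cdot\partial_\beta u-\tfrac12\eta_{\alpha\beta}\,\partial^\gamma u\cdot\partial_\gamma u$$
satisfies $\partial^\alpha T_{\alpha\beta}=0$ in the sense of distributions. Thus no external force acts on the singularity. Our result is the following.

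\begin{theorem}\label{main}
Let $K\subset\R^3\setminus\{0\}$ be compact. There are $\ve_0,C>0$ with the following property. Suppose that $|u_0|=1$ and $u_0\cdot u_1=0$, that $(u_0,u_1)=(x/|x|,0)$ outside $K$, and that
$$\ve:=\|u_0-x/|x|\,\|_{H^{10}}+\|u_1\|_{H^9}\le\ve_0.$$
Then \eqref{WM}, \eqref{data} has a global conservative weak solution $u$. It is of class $C^2$ outside the graph of a $C^2$ curve $\zeta:[0,\infty[\,\to\R^3$, and
\begin{itemize}
\item[(a)] $|\dot\zeta(x^0)|\le C\ve(1+x^0)^{-9/8}$, so that $\zeta$ has a limit $\zeta_\infty$;
\item[(b)] $\displaystyle\sup_{x\ne\zeta(x^0)}\Big|u(x^0,x)-\frac{x-\zeta(x^0)}{|x-\zeta(x^0)|}\Big|\le C\ve(1+x^0)^{-3/4}$;
\item[(c)] $\displaystyle\Big|\zeta_\infty+\frac3{8\pi}\int_{\R^3}\frac{u_1(x)}{|x|}\,dx\Big|\le C\ve^2$.
\end{itemize}
\end{theorem}

By (c), the singular point really moves. The solution is unique in a class of maps with one singular world line, see Remark \ref{uniq}. We make no claim about uniqueness among all conservative weak solutions, or about the model with a core of finite size.

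We work on the future light cones of the unknown world line, in a rescaled form of the coordinates of Newman and Unti \cite{NU}. The Lorentz frame along the world line is an unknown, too. It is fixed by requiring that the tangent map at the singularity be the identity. The linearized operator then has a conical singularity, and its indicial root $0$ has the six-dimensional eigenspace of conformal vector fields on $S^2$. As in Kondrat'ev's theory \cite{Ko}, we use weighted spaces. To these we add the finite-dimensional space of asymptotics belonging to the root $0$. This is the device by which Roidos and Schrohe \cite{RS} obtain domains of bounded functions for parabolic equations on conic manifolds. In our problem the coefficient of this asymptotic term is the acceleration and angular velocity of the frame.

The frame enters the principal part of the equation, so that a direct iteration loses a derivative. As is common for free boundary problems, we therefore take a material derivative of $u$ as a further unknown. It solves a wave equation, and $u$ is recovered from an elliptic equation on each cone. Decay comes from a multiplier of the type introduced by Dafermos and Rodnianski \cite{DR}.

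Section 2 contains the coordinates and the function spaces. The elliptic and the hyperbolic linear problems are solved in Section 3. In Section 4 we treat the nonlinear equation with a given right hand side. Section 5 reduces the Cauchy problem to this case and proves Theorem \ref{main}.

\section{Notation and Preliminary Results}
\subsection{Coordinates attached to a world line}
Let $e_0=(1,0)$ and $\fg=\mathfrak{so}(1,3)$. The Lorentz group acts on the cone $\{(r,rn):r>0,\ n\in S^2\}$, and hence on $S^2$ by M\"obius maps $n\mapsto\Lambda n$. Put $\vt=r\partial_r$. The element $\Omega:(y^0,y)\mapsto(p\cdot y,\,y^0p+q\times y)$ of $\fg$ generates the vector field
$$B_\Omega=h_\Omega\vt+X_\Omega,\qquad h_\Omega=p\cdot n,\qquad X_\Omega=p-(p\cdot n)n+q\times n.$$
We have ${\rm div}X_\Omega=-2h_\Omega$. The index $\Omega$ is often omitted.

Let $\Omega:\R\to\fg$ be integrable, sufficiently smooth, and zero for $t\le0$. Define $\Lambda$ and $\xi$ by $\dot\Lambda=\Lambda\Omega$ and $\dot\xi=e^t\Lambda e_0$, with $\Lambda=I$ and $\xi=(e^t-1)e_0$ for $t\le0$. Then
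$$\Phi(t,r,n)=\xi(t)+R\,\Lambda(t)(1,n),\qquad R=e^tr,$$
is a diffeomorphism from $\R\times\,]0,\infty[\,\times S^2$ onto the interior of the future light cone of $-e_0$, with the timelike curve $\xi$ removed. We write $\nabla$ and $\Delta_S$ for the covariant derivative and the Laplacian on $S^2$, and let
$$D=\partial_t-B_{\Omega(t)},\qquad \cT=2r(\vt+1),\qquad \cR=(1+2r)\vt(\vt+1).$$

\begin{lemma}\label{coord}
In these coordinates
\begin{align*}
R^2\Box f&=-\cT Df+\cR f+\Delta_Sf,\\
R^2\partial^\alpha f\,\partial_\alpha f&=\vt f\,\big((1+2r)\vt f-2rDf\big)+|\nabla f|^2.
\end{align*}
\end{lemma}

\begin{proof}
With $\varsigma=dr+r(1+h)dt$ and $\varpi=dn+Xdt$ we have
\begin{equation}\label{dPhi}
d\Phi=e^t\Lambda\big[e_0\,dt+(1,n)\varsigma+(0,r\varpi)\big].
\end{equation}
So the metric is $e^{2t}(-dt^2-2\,dt\,\varsigma+r^2|\varpi|^2)$, and the volume element is $e^{4t}r^2dt\,dr\,dn$. The frame dual to $(dt,\varsigma,\varpi)$ is $(E,\partial_r,\nabla)$ with $E=D-\vt$. This gives the second formula. The divergence of $E$ with respect to $e^{2t}r^2dt\,dr\,dn$ is $-1-h$, and $(E-1-h)\partial_r=\partial_rE$. Hence
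$$e^{2t}\Box=(\partial_r+2/r)(\partial_r-E)-\partial_rE+r^{-2}\Delta_S,$$
which is the first formula.
\end{proof}

\begin{remark}\label{LW}\rm
The map $\Lambda(t)n$ is the direction in which a point lies as seen from its retarded position on $\xi$. It is annihilated by $D$ and $\vt$, and it is harmonic in $n$. By Lemma \ref{coord} it solves \eqref{WM} off the curve, for every $\Omega$. This is a case of the fact, due to Baird and Wood \cite{BW}, that shear-free ray congruences define harmonic morphisms. Its gradient is locally $O(1/R)$, so it is a weak solution. Extended by $x/|x|$ to $x^0\le|x|$, it has the data $(x/|x|,0)$. The hedgehog is therefore not stable among all weak solutions.
\end{remark}

\subsection{The equation near the hedgehog}
Let $\Pi$ be the orthogonal projection onto $T_nS^2$. We write
$$U=u\circ\Phi=w+\sigma n,\qquad w\in T_nS^2,\qquad \sigma=\sigma(w)=\sqrt{1-|w|^2}.$$
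On such fields $w$, the operators $B$ and $D$ act through the covariant derivative. Let
$$\cA(w)=-\Pi\Delta_SU-|\nabla U|^2w=Lw-Q(w),$$
where $L=\nabla^*\nabla-1$ and $Q(w)=2\nabla\sigma+(|\nabla U|^2-2)w$. The remainder $Q$ is an analytic function of $(w,\nabla w)$ which vanishes to second order at zero. The operator $L$ is the Hodge Laplacian minus $2$. Its eigenvalues are thus $0,4,10,\ldots$, and its kernel is $\cK=\{X_\Omega:\Omega\in\fg\}$. We denote by $\Pi_0$ the orthogonal projection onto $\cK$. M\"obius maps are harmonic, so for small $\beta\in\fg$
\begin{equation}\label{moeb}
m(\beta):=\Pi(e^\beta n)=X_\beta+O(|\beta|^2),\qquad \cA(m(\beta))=0.
\end{equation}

The left hand side of \eqref{WM} is orthogonal to $U$, and $U\cdot n>0$. It therefore vanishes if and only if its image under $\Pi$ does. Put $v=\Pi DU$ and
\begin{align*}
\Gamma(w)(y_1,y_2)&=\big(y_1\cdot y_2+\sigma^{-2}(w\cdot y_1)(w\cdot y_2)\big)w,\\
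\cN(w,v)&=\Gamma(w)\big(\vt w,(1+2r)\vt w-2rv\big),\\
\cF(w,v)&=\cT v-\cR w+\cA(w)-\cN(w,v).
\end{align*}
By Lemma \ref{coord}, Equation \eqref{WM} off the curve is the case $F=0$ of
\begin{equation}\label{sys}
\cF(w,v)=F,\qquad v=Dw-\sigma X_\Omega.
\end{equation}
We will require $w\to0$ as $r\to0$. This condition determines $\Omega$.

\subsection{Weighted spaces}
Fix $\delta=9/8$. For $0<T\le\infty$ let $M_T=\{t<T\}\times\,]0,\infty[\,\times S^2$. All constants will be independent of $T$. Let $J_1,J_2,J_3$ be the Lie derivatives along the rotation fields of $S^2$. By $Z^\alpha$ we mean a product of $|\alpha|$ operators from $\{\partial_t,\vt,J_1,J_2,J_3\}$.

\begin{definition}
Let $\mu_{a,b}=r^{-a}(1+r)^{a+b}$. The space $\cH^k_{a,b}$ consists of the functions, or tensor fields, on $M_T$ which vanish for $t\le0$ and have finite norm
$$\|f\|^2_{k;a,b}=\sum_{|\alpha|\le k}\int_{M_T}e^{2\delta t}\mu_{a,b}^2\,|Z^\alpha f|^2\,dt\,\frac{dr}r\,dn.$$
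We say that its elements have {\em type} $(a,b)$. The corresponding space of $\fg$-valued functions of $t$ alone is $H^k_\delta$, with norm $|\cdot|_k$.
\end{definition}

Let $k\ge3$. Sobolev's inequality in the four variables $(t,\log r,n)$ gives
\begin{equation}\label{sob}
|Z^\alpha f|\le Ce^{-\delta t}r^a(1+r)^{-a-b}\|f\|_{k;a,b},\qquad|\alpha|\le k-3.
\end{equation}
The uniformly local space $H^k$ in these variables is a Banach algebra $\cB^k$. If $\mu_{a',b'}f\in\cB^k$, then multiplication by $f$ maps $\cH^k_{a,b}$ to $\cH^k_{a+a',b+b'}$. In particular, types add under multiplication, and a factor $r$ adds $(1,-1)$. Analytic functions of small elements of $\cB^k$ lie in $\cB^k$.

We use the spaces $\cY^k=\cH^k_{1/4,1/4}$, $\cX^k$ and $\cE^k_a$, the last two with the norms
\begin{align*}
\|v\|_{\cX^k}&=\|(\vt+1)v\|_{k;-\frac14,\frac54}+\|(v,\nabla v)\|_{k;-\frac14,\frac34}+\|\partial_tv\|_{k;-\frac54,\frac34},\\
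\|\psi\|_{\cE^k_a}&=\|(\psi,\vt\psi)\|_{k;a,\frac34}+\|(\nabla\vt\psi,L\psi,\cR\psi)\|_{k;a,\frac14}.
\end{align*}
Finally, $\kappa=\kappa(r)$ is a smooth function which equals $0$ near $r=0$ and $1$ near $r=\infty$.

\section{The Linearized Problem}
\subsection{The elliptic operator}

\begin{lemma}\label{ell}
Let $k\ge0$.
\begin{itemize}
\item[(a)] For $\frac14\le a\le\frac34$, the map $(\psi,\beta)\mapsto(L-\cR)(\psi+\kappa X_\beta)$ is an isomorphism from $\cE^k_a\times H^k_\delta$ to $\cH^k_{a,1/4}$.
\item[(b)] If $v,\vt v\in\cH^0_{-1/4,3/4}$ and $(L-\cR)v\in\cY^k$, then $v=\psi-(1-\kappa)X_\beta$ with $\psi\in\cE^k_{1/4}$ and $\beta\in H^k_\delta$. We then write $v|_{r=0}=-X_\beta$.
\end{itemize}
\end{lemma}

\begin{proof}
The variable $t$ is a parameter. We expand in eigenfields of $L$, and all integrals in this proof are taken with respect to $dr/r$.

First consider an eigenvalue $\lambda\ge4$, and allow $-\frac14\le a\le\frac34$. For $y\in C_c^\infty(]0,\infty[)$ and $c\in\R$,
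$$-\int r^cy\,\vt(\vt+1)y=\int|\vt(r^{c/2}y)|^2+\frac{c(2-c)}4\int r^cy^2.$$
Let $\mu^2=r^{-2a}+r^{1/2}$, which is comparable to $\mu_{a,1/4}^2$. Apply the identity to the four powers in $(1+2r)\mu^2$. The terms of order zero add up to at least $\int(\frac38r^{3/2}-\frac{31}{16}\mu^2)y^2$. Hence, with $\|y\|^2_{\cV_a}=\int\mu_{a,3/4}^2(y^2+|\vt y|^2)$ and some $c_0>0$,
$$\int\mu^2y\,(\lambda-\cR)y\ge c_0\Big(\|y\|_{\cV_a}^2+\lambda\int\mu^2y^2\Big).$$
The associated bilinear form is bounded on $\cV_a$, where $C_c^\infty$ is dense. By the Lax-Milgram lemma, $(\lambda-\cR)y=f$ has a unique solution in $\cV_a$, and
$$\lambda\|y\|^2_{\cV_a}+\int\mu^2\big(\lambda^2y^2+|\cR y|^2\big)\le C\int\mu^2f^2.$$
This proves (a) on $\cK^\perp$ for $k=0$. The operators $\partial_t$ and $J_i$ commute with $L-\cR$. Moreover $\vt y\in\cV_a$, and
$$(\lambda-\cR)\vt y=\vt f+\frac{2r}{1+2r}\cR y.$$
The general case follows by induction on $k$.

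On $\cK$ the equation is $(\vt+1)\vt y=-f/(1+2r)$. The operator $(\vt+1)^{-1}f=r^{-1}\int_0^rr'f(r')\,dr'/r'$ is bounded on $\cH^k_{a,3/4}$. It yields $\vt y$ of type $(a,\frac34)$. Put $y=\int_0^r\vt y$ and $X_\beta=\int_0^\infty\vt y$. Then $\beta\in H^k_\delta$, and $\psi=y-\kappa X_\beta$ has type $(a,\frac34)$ by Hardy's inequality. The homogeneous solutions $c_1+c_2/r$ are excluded by the weight at $0$. This proves (a).

For (b), choose $\psi+\kappa X_\beta$ by (a) with the same image as $v$. On $\cK^\perp$ the two agree, by uniqueness in $\cV_{-1/4}$. On $\cK$ they differ by $c_1+c_2/r$. The weights force $c_2=0$ and $c_1=-X_\beta$.
\end{proof}

\subsection{The wave operator}
Let $\cP_\Omega=\cT D-\cR+L$. Since $\cT D=2rD(\vt+1)$, we have $\cT Dv\in\cY^{k-1}$ for $v\in\cX^k$ and $\Omega\in H^k_\delta$, $k\ge3$. If also $\cP_\Omega v\in\cY^k$, then Lemma \ref{ell}(b) applies with $k-1$ in place of $k$. So $v|_{r=0}$ is defined, a priori with only $k-1$ derivatives. The next result recovers the missing one. We identify $\cK$ with $\fg$.

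\begin{proposition}\label{hyp}
Let $3\le k\le5$, and let $|\Omega|_k$ be sufficiently small. For each $G\in\cY^k$ there is a unique $v\in\cX^k$ with $\cP_\Omega v=G$, and
$$\|v\|_{\cX^k}+\big|\,v|_{r=0}\big|_k\le C\|G\|_{\cY^k}.$$
\end{proposition}

\begin{proof}
It suffices to treat $T<\infty$. In this proof $\skp{\cdot,\cdot}$ and $|\cdot|$ refer to $L^2(S^2)$, and ${\bf I}(A)=\int_0^Te^{2\delta t}A\,dt$.

{\em Step 1: The basic inequality.} Let $P$ be the identity or the orthogonal projection onto a finite sum of eigenspaces of $L$ which includes $\cK$. Suppose that $v=Pv$ and $P\cP_\Omega v=PG$. With $\phi=rv$, $\chi=\phi_r=(\vt+1)v$ and $f=G/r$, this reads
\begin{equation}\label{phi}
2PD\chi-(1+2r)\chi_r+r^{-2}L\phi=Pf.
\end{equation}
Let
$$g=(1+2r)^{3/2}+\tfrac16r^{1/2},\qquad \nu=r^{-1/2}+r^{3/2},\qquad c=1+2r+2rh.$$
Multiplying \eqref{phi} by $g\chi$ and using ${\rm div}X=-2h$, we obtain
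\begin{multline*}
\partial_t(g|\chi|^2)+\tfrac12\partial_r\big(gr^{-2}\skp{L\phi,\phi}-g\skp{c\chi,\chi}\big)\\
+\skp{(\tfrac12(gc)_r-2gh)\chi,\chi}-\tfrac12(gr^{-2})_r\skp{L\phi,\phi}=g\skp{f,\chi}.
\end{multline*}
As $2\delta=\frac94$, we have
$$\tfrac12\big((1+2r)g\big)_r-2\delta g\ge\tfrac18(1+2r)^{3/2}+\tfrac1{24}r^{-1/2},\qquad-(gr^{-2})_r\ge\tfrac12gr^{-3}.$$
The zero order terms containing $h$ are $O(\sup|\Omega|\,\nu|\chi|^2)$ and can be absorbed. Since $L\ge0$, we get for $r_0\le1\le r_1$
\begin{multline}\label{basic}
{\bf I}\Big(\int_{r_0}^{r_1}\big(\nu|\chi|^2+gr^{-3}\skp{L\phi,\phi}\big)dr+|\chi(r_0)|^2\Big)\\
\le C\,{\bf I}\Big(\int_{r_0}^{r_1}\frac{g^2}\nu|f|^2dr+\skp{Lv,v}(r_0)+r_1^{5/2}|\chi(r_1)|^2\Big).
\end{multline}
The term containing $f$ is bounded by $C\|G\|^2_{\cY^0}$.

{\em Step 2: Uniqueness.} Let $v\in\cX^k$ and $G=0$. By Lemma \ref{ell}(b) and $v|_{r=0}\in\cK$, the function ${\bf I}(\skp{Lv,v})$ is integrable near $r=0$ with respect to $dr/r$. The same holds for ${\bf I}(r^{5/2}|\chi|^2)$ near $r=\infty$. So the right hand side of \eqref{basic} tends to zero along suitable sequences $r_0\to0$, $r_1\to\infty$. Thus $\chi=0$, and $v=0$ by the weight at $0$.

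{\em Step 3: Approximate solutions.} Let $\Omega$ and $G$ be smooth and $P$ of finite rank. We solve \eqref{phi} on $r_0\le r\le r_1$ with
$$\phi(r_0)=0,\qquad\chi(r_1)=0,\qquad\phi=0\ \text{ for }t\le0.$$
This is a symmetric hyperbolic system for $\chi$ in the two variables $(t,r)$, with principal part $2\partial_t-PcP\,\partial_r$ and $PcP>0$. All characteristics enter at $r_1$ and leave at $r_0$. The term $r^{-2}L\int_{r_0}^r\chi\,dr'$ is a bounded perturbation. Hence there is a smooth solution. Until the end of Step 4, norms are taken over $r_0\le r\le r_1$, and constants do not depend on $r_0,r_1,P$.

The last two terms in \eqref{basic} vanish. We have $|\nabla\phi|^2=\skp{L\phi,\phi}+|\phi|^2$, and Hardy's inequality holds since $\phi(r_0)=0$. Therefore
\begin{equation}\label{tan}
{\bf I}\Big(\int\big(\nu|\chi|^2+(r^{-5/2}+r^{-3/2})(|\phi|^2+|\nabla\phi|^2)\big)dr+|\chi(r_0)|^2\Big)\le C\|G\|_{\cY^0}^2.
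\end{equation}

To estimate $\phi_t$, put
$$\omega=rDv=\phi_t-h(r\chi-\phi)-\nabla_X\phi,\qquad\gamma=\frac{r^{-1/2}}{1+r},\qquad\tilde g(r)=\int_r^{r_1}\gamma\,dr'.$$
Then $\omega_r=D\chi$ and $0\le\tilde g\le C(1+r)^{-1/2}$. Multiply \eqref{phi} by $\tilde gP\omega$ and integrate. There are no boundary terms at $r_1$. Those at $r_0$ are $O(|\chi(r_0)|^2)$, as $\omega(r_0)=-r_0h\chi(r_0)$. Up to these terms, the result is
\begin{multline*}
\int\gamma|P\omega|^2dr+\int\big((1+2r)\tilde g\big)_r\skp{\chi,P\omega}\,dr+\int(1+2r)\tilde g\skp{\chi,D\chi}\,dr\\
+\int\tilde gr^{-2}\skp{L\phi,\omega}\,dr=\int\tilde g\skp{f,P\omega}\,dr.
\end{multline*}
The second and the last integral are handled by the Cauchy-Schwarz inequality, using $|((1+2r)\tilde g)_r|^2\le C\gamma\nu$ and $\tilde g^2\le C\gamma g^2/\nu$. For the other two we have
\begin{align*}
\skp{\chi,D\chi}&=\tfrac12\partial_t|\chi|^2-\tfrac12r\partial_r\skp{h\chi,\chi}-\skp{h\chi,\chi},\\
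\skp{L\phi,\omega}&=\tfrac12\partial_t\skp{L\phi,\phi}-\tfrac12r\partial_r\skp{h\nabla\phi,\nabla\phi}+O\big(|\phi|^2+|\nabla\phi|^2+r^2|\chi|^2\big).
\end{align*}
We apply ${\bf I}$ and integrate by parts in $t$ and $r$. The terms at $t=T$ are nonnegative, and all others are controlled by \eqref{tan}. So ${\bf I}(\int\gamma|P\omega|^2dr)\le C\|G\|^2_{\cY^0}$. By \eqref{tan} and the definition of $\omega$, the same bound holds for $\phi_t$ in place of $P\omega$. Written in terms of $v$, these estimates say
\begin{equation}\label{k0}
\|v\|_{\cX^0}^2+{\bf I}(|\chi(r_0)|^2)\le C\|G\|^2_{\cY^0}.
\end{equation}

{\em Step 4: Higher derivatives.} Let $N_i$ be the part of $\|v\|_{\cX^k}$ which involves only those $Z^\alpha$ with at most $i$ factors $\vt$. The operators $\partial_t$ and $J_i$ commute with $P$, $L$ and the boundary conditions. Their commutator with $B_\Omega$ is $B_{\tilde\Omega}$, where $\tilde\Omega$ is $\dot\Omega$ or a Lie bracket of $\Omega$ with a fixed element of $\fg$. If $|\alpha|\le k$ and $Z^\alpha$ contains no $\vt$, then $Z^\alpha v$ thus solves the problem of Step 3 with right hand side $Z^\alpha G+2r[Z^\alpha,B]\chi$. The commutator contains at most $k$ derivatives of $\chi$. By Sobolev's inequality in $t$, this term has $\cY^0$-norm at most $C|\Omega|_kN_k$. From \eqref{k0} we get
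$$N_0+\big|\Pi_0\chi(r_0)\big|_k\le C\|G\|_{\cY^k}+C|\Omega|_kN_k.$$
Radial derivatives are expressed through
$$(1+2r)\vt\chi=2r\partial_t\chi+Lv-PG-2rPB\chi,\qquad\vt v=\chi-v.$$
Apply to these relations $Z^\alpha$, and to the second also $Z^\alpha\nabla$ and $Z^\alpha\partial_t$, where $|\alpha|\le k-1$ and $Z^\alpha$ has at most $i-1$ factors $\vt$. Comparing weights gives
$$N_i\le C\big(N_{i-1}+\|G\|_{\cY^k}+|\Omega|_kN_k\big).$$
For small $|\Omega|_k$ it follows that $N_k+|\Pi_0\chi(r_0)|_k\le C\|G\|_{\cY^k}$.

{\em Step 5: The limit.} Approximate the given $\Omega$ and $G$ by smooth ones, and let $r_0\to0$, $r_1\to\infty$, $P\to I$. A subsequence converges weakly to a solution $v\in\cX^k$ with the asserted bound, and $\Pi_0\chi(r_0)$ converges weakly in $H^k_\delta$ to some $v_0$. By \eqref{phi},
$$(1+2r)\Pi_0\chi_r=\Pi_0(2D\chi-f).$$
On $r\le1$ the right hand side is bounded in $L^2(r^{1/2}dr;H^0_\delta)$. Hence $|\Pi_0\chi(r)-\Pi_0\chi(r_0)|_0\le Cr^{1/4}$ uniformly. For the limit this gives $|\Pi_0\chi(r)-v_0|_0\le Cr^{1/4}$. Since $v=r^{-1}\int_0^r\chi\,dr'$, we conclude that $v|_{r=0}=v_0$.
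\end{proof}

\section{The Nonlinear Equation}
The unknown is
$$z=(v,\psi,\beta,\Omega)\in\cZ^k:=\cX^k\times\cE^k_{3/4}\times H^k_\delta\times H^k_\delta,\qquad w=\psi+\kappa\,m(\beta).$$
We abbreviate $m=m(\beta)$. For the moment no relation between $v$ and $w$ is assumed.

\subsection{Two identities}
By \eqref{moeb} we have $Lm=Q(m)$. Therefore
\begin{gather}
\cF(w,v)=\cT v+(L-\cR)(\psi+\kappa X_\beta)-\cM(z),\label{id1}\\
\cM(z)=\cN(w,v)+Q(w)-\kappa Q(m)+(\cR\kappa)(m-X_\beta).\nonumber
\end{gather}

Next we apply $D+h$ to $\cF(w,v)$. Note that $D$ commutes with $\vt$ and that $(D+h)(rf)=rDf$. Let $\cN_w$ be the linearization of $\cN$ with respect to $w$, and put $\cS=-\cR+\cA'(w)-\cN_w$. Then
\begin{align*}
(D+h)\cT v&=\cT Dv,\\
(D+h)\cR w&=\cR Dw+h\vt(\vt+1)w,\\
(D+h)\cA(w)&=\cA'(w)(Dw+Bw)-(B-h)\cA(w),\\
(D+h)\cN&=\cN_wDw-2r\Gamma(w)(\vt w,Dv)+h\Gamma(w)(\vt w,\vt w).
\end{align*}
Writing $Dw=e+v+\sigma X$, we obtain
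\begin{equation}\label{id2}
(D+h)\cF(w,v)=\cP_\Omega v-\cG(z)+\cS e,\qquad e=Dw-v-\sigma X,
\end{equation}
where
\begin{align*}
\cG(z)={}&Q'(w)v+\cN_w(v+\sigma X)-2r\Gamma(w)(\vt w,Dv)+(\cR\sigma)X\\
&+h\vt(\vt+1)w+h\Gamma(w)(\vt w,\vt w)-\cG_0(w),\\
\cG_0(w)={}&\cA'(w)(\sigma X+Bw)-(B-h)\cA(w).
\end{align*}
The third derivatives in $\cG_0$ cancel. So $\cG_0$ is linear in $\Omega$ and of second order in $w$, with derivatives $\vt$ and $\nabla$ only. Moreover
\begin{equation}\label{G0}
\cG_0(m(\beta))=0\quad\text{for all small }\beta,\text{ including }\beta=0.
\end{equation}
Indeed, $\cA(m)=0$, and $\sigma(m)X+Bm=\frac d{ds}\Pi(e^\beta e^{s\Omega}n)|_{s=0}$ is tangent to the family \eqref{moeb}, hence in the kernel of $\cA'(m)$.

\begin{lemma}\label{nonlin}
Let $k\in\{4,5\}$ and let $\rho$ be small. On the ball of radius $\rho$ in $\cZ^k$, the maps $\cM$ and $\cG$ take values in $\cH^k_{3/4,1/4}$ and $\cY^k$, respectively. They vanish at $0$ and have Lipschitz constant at most $C\rho$.
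\end{lemma}

\begin{proof}
The derivatives of $w$ of order at most two in $\vt,\nabla$, multiplied by $\mu_{3/4,0}$, have norm $O(\rho)$ in $\cB^k$. Furthermore, we have the types
$$\begin{array}{c|c|c|c|c}
\vt w&(1+r)\vt w,\ rv&v,\ \vt v,\ \nabla v&rDv&\cR w\\\hline
(\frac34,\frac34)&(\frac34,-\frac14)&(-\frac14,\frac34)&(-\frac14,-\frac14)&(\frac34,\frac14)
\end{array}$$
and the derivatives of $\psi$ of order at most two in $\vt,\nabla$ have type $(\frac34,\frac14)$.

In $\cM$, the term $\cN$ has type $(\frac32,\frac12)$. The difference $Q(w)-Q(\kappa m)$ is a sum of products of $\psi$ or $\nabla\psi$ with factors of size $O(\rho)$ in $\cB^k$. What remains has compact support in $r$ and is quadratic in $\beta$.

In $\cG$, the term $Q'(w)v$ has type $(\frac12,\frac34)$. With $\ell=(1+2r)\vt w-2rv$,
\begin{equation}\label{Nw}
\cN_wy=(\Gamma'(w)y)(\vt w,\ell)+\Gamma(w)\big(\vt y,\ell+(1+2r)\vt w\big).
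\end{equation}
For $y=v+\sigma X$, the derivative $\vt y$ has type $(-\frac14,\frac34)$, so $\cN_wy$ has type $(\frac12,\frac12)$. The term containing $Dv$ has this type, too. Since
$$\cR\sigma=\sigma'(w)\cR w+(1+2r)\sigma''(w)(\vt w,\vt w),$$
the next three terms have type $(\frac34,\frac14)$. So has $\cG_0(w)-\cG_0(\kappa m)$. By \eqref{G0}, $\cG_0(\kappa m)$ has compact support in $r$ and is of size $O(|\Omega|_k|\beta|_k)$.

Each of these terms is a product of at least two factors of size $O(\rho)$, with coefficients depending analytically on $z$. This also gives the Lipschitz bound.
\end{proof}

\subsection{Existence and uniqueness}

\begin{theorem}\label{forced}
There are $\ve_1,C>0$ such that for every $F$ with $\|F\|_{6;3/4,1/4}\le\ve_1$ the system \eqref{sys} has a solution $z\in\cZ^5$ on $M_\infty$ with
$$\|z\|_{\cZ^5}\le C\|F\|_{6;3/4,1/4}\qquad\text{and}\qquad\Lambda=e^\beta.$$
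Any solution in $\cZ^5$ on some $M_T$ is the restriction of $z$.
\end{theorem}

\begin{proof}
For $z$ in the closed ball of radius $\rho$ in $\cZ^5$ we define $\Theta(z)=(v',\psi',\beta',\Omega')$ by
\begin{gather*}
\cP_\Omega v'=\cG(z)+(D+h)F,\qquad X_{\Omega'}=-v'|_{r=0},\\
(L-\cR)(\psi'+\kappa X_{\beta'})=\cM(z)+F-\cT v'.
\end{gather*}
Note that $\cT$ maps $\cX^k$ to $\cH^k_{3/4,1/4}$. By Proposition \ref{hyp} and Lemmas \ref{ell} and \ref{nonlin},
$$\|\Theta(z)\|_{\cZ^5}\le C\big(\|F\|_{6;3/4,1/4}+\rho\|z\|_{\cZ^5}\big).$$
For two arguments $z_1,z_2$ we have
$$\cP_{\Omega_1}(v_1'-v_2')=\cG(z_1)-\cG(z_2)+(h-B)_{\Omega_1-\Omega_2}F+\cT B_{\Omega_1-\Omega_2}v_2',$$
and $\|\cT B_\Omega v\|_{\cY^4}\le C|\Omega|_4\|v\|_{\cX^5}$. If $\ve_1\le\rho$, the same three results with $k=4$ show that $\Theta$ has Lipschitz constant $C\rho$ in the norm of $\cZ^4$. By weak compactness the ball is complete in this norm. Choosing first $\rho$ and then $\ve_1$ small, we obtain a unique fixed point $z$. It satisfies the asserted estimate, and $\|z\|_{\cZ^5}\le\rho/2$.

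By \eqref{id1} we have $\cF(w,v)=F$, and \eqref{id2} then gives $\cS e=0$. We have to show that $e=0$. By Lemma \ref{ell}(b), $v=\psi_v-(1-\kappa)X$ with $\psi_v\in\cE^4_{1/4}$. Hence $e=\tilde\psi+\kappa(Dm-\sigma(m)X)$, where
$$\tilde\psi=D\psi-h(\vt\kappa)m-\psi_v-\big(\sigma(w)-(1-\kappa)-\kappa\sigma(m)\big)X\in\cE^4_{1/4}.$$
Moreover,
$$Dm-\sigma(m)X=\Pi D(e^\beta n)=m'(\beta)\tilde\beta,\qquad\tilde\beta=(d\exp_\beta)^{-1}\big(\partial_te^\beta-e^\beta\Omega\big)\in H^4_\delta.$$
Since $\cA'(m)m'(\beta)=0$, the equation $\cS e=0$ becomes
\begin{multline*}
(L-\cR)(\tilde\psi+\kappa X_{\tilde\beta})=Q'(w)\tilde\psi+\kappa\big(Q'(w)-Q'(m)\big)m'(\beta)\tilde\beta\\
+(\cR\kappa)\big(m'(\beta)\tilde\beta-X_{\tilde\beta}\big)+\cN_we.
\end{multline*}
We use \eqref{Nw} and $\kappa(w-m)=\kappa\psi-\kappa(1-\kappa)m$. As in Lemma \ref{nonlin}, the $\cY^4$-norm of the right hand side is at most $C\rho(\|\tilde\psi\|_{\cE^4_{1/4}}+|\tilde\beta|_4)$. For small $\rho$, Lemma \ref{ell}(a) with $a=\frac14$ yields $\tilde\psi=0$ and $\tilde\beta=0$. Thus $e=0$. Also $\partial_te^\beta=e^\beta\Omega$, so $e^\beta=\Lambda$.

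Conversely, let $\hat z$ solve \eqref{sys} on $M_T$, and suppose that its norm on $M_{T'}$ is at most $\rho$. Then $\hat v|_{r=0}=-X_{\hat\Omega}$, because $\hat w$ and $D\hat w$ tend to zero as $r\to0$. By \eqref{id1} and \eqref{id2}, $\hat z$ is a fixed point of $\Theta$ on $M_{T'}$. So is the restriction of $z$. Hence the two agree there, and the norm is at most $\rho/2$. This norm depends continuously on $T'$ and vanishes for $T'=0$. Therefore $\hat z=z$ on $M_T$.
\end{proof}

\section{The Cauchy Problem}
By scaling we may assume that $K\subset\{4\le|x|\le R_1\}$.

\subsection{The exterior region}
Radiation does not reach the origin before time $4$. We first solve the equation up to null infinity in the region where $x^0-|x|\le2$, using the conformal method of Christodoulou \cite{Ch}. Here $\Omega=0$, so that $R=|x|$ and $x^0-R=e^t-1$. Let $t_0=\log2$ and $t_1=\log3$.

\begin{lemma}\label{exterior}
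For small $\ve$, the problem \eqref{WM}, \eqref{data} has a solution $u_\ext=w_\ext+\sigma n$ on $\{x^0\ge0,\ x^0-R\le2\}$ such that $w_\ext$ is of class $C^8$, vanishes for $x^0+R\le4$, and satisfies $|w_\ext|\le C\ve/R$. For $0\le t\le t_1$ and $|\alpha|\le7$,
$$r\,|Z^\alpha(w_\ext,\nabla w_\ext)|+r^2|Z^\alpha(\vt+1)w_\ext|\le C\ve.$$
\end{lemma}

\begin{proof}
Let $\tau_\pm=\arctan(x^0\pm R)$ and $\phi=Rw$. Then
$$\iota:=\frac1R=\frac{2\cos\tau_+\cos\tau_-}{\sin(\tau_+-\tau_-)},$$
and \eqref{WM} is equivalent to
\begin{equation}\label{conf}
\partial_+\partial_-\phi+\frac{L\phi-\iota^{-1}Q(\iota\phi)}{\sin^2(\tau_+-\tau_-)}=-\iota^{-1}\Gamma(\iota\phi)\big(\partial_+(\iota\phi),\partial_-(\iota\phi)\big),
\end{equation}
where $\partial_\pm=\partial/\partial\tau_\pm$. Since $Q$ and $\Gamma$ vanish at zero, this is a semilinear wave equation which is smooth across $\iota=0$. In particular it is smooth, for small $\phi$, near the compact set
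$$\{\tau_++\tau_-\ge0,\ -\arctan R_1\le\tau_-\le\arctan2,\ \arctan4\le\tau_+\le\pi/2\}.$$
Outside a neighborhood of this set, replace $\iota$ and $\sin^{-2}(\tau_+-\tau_-)$ by functions with bounded derivatives on $\R^2$, the second one bounded below by a positive constant. The resulting equation on $\R^2\times S^2$ has the solution $0$. By the standard local theory \cite[Section 6.4]{Ho}, data of size $\ve$ in $H^{10}\times H^9$ give a solution for $0\le\tau_++\tau_-\le\pi$ of size $O(\ve)$ in $H^{10}$, and hence in $C^8$. By finite speed of propagation it is supported in $\tau_-\ge-\arctan R_1$, $\tau_+\ge\arctan4$. So it solves the unmodified equation in our region.

For $0\le t\le t_1$, the functions $s=e^t$ and $\iota$ are smooth coordinates up to $\tau_+=\pi/2$. In these coordinates $\partial_t=s\partial_s-\iota\partial_\iota$ and $\vt=-\iota\partial_\iota$. The estimates follow from $w=\iota\phi$ and $(\vt+1)w=-\iota^2\partial_\iota\phi$.
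\end{proof}

\subsection{Proof of Theorem \ref{main}}
{\em Construction.} Choose a smooth $\theta(t)$ with $\theta=0$ for $t\le0$ and $\theta=1$ for $t\ge t_0$. Let $\tilde w=\theta w_\ext$. Put $F=\cF(\tilde w,\partial_t\tilde w)$ for $t\le t_1$ and $F=0$ for $t\ge t_1$. Then $F$ is supported in $0\le t\le t_0$, $r\ge\frac13$. By Lemma \ref{exterior}, $\|F\|_{6;3/4,1/4}\le C\ve$.

Let $z$ be the solution given by Theorem \ref{forced}. On $M_{t_1}$, the quadruple $(\partial_t\tilde w,\tilde w,0,0)\in\cZ^5$ also solves \eqref{sys}, so it equals $z$ there. We may therefore define $u=u_\ext$ for $x^0-|x|\le2$ and $u=(w+\sigma n)\circ\Phi^{-1}$ on $\Phi(\{t\ge t_0\})$. Let $\zeta$ be the curve whose graph is $\xi$. By \eqref{sob}, $u$ is of class $C^2$ off this graph. It solves \eqref{WM} there and has the data \eqref{data}.

{\em Conservation.} Locally in $t$, \eqref{sob} shows that $w$ and $Zw$ are $O(r^{3/4})$ as $r\to0$. By \eqref{dPhi}, the derivatives of $u$ in the directions $\Lambda e_0$ and $N=\Lambda(0,n)$ are $O(r^{-1/4})$. For a unit vector $\tau\perp n$, the derivative in the direction $\Lambda(0,\tau)$ is $R^{-1}\tau+O(r^{-1/4})$. Thus $u\in H^1_{loc}$. The tube $r=r_0$ has area $O(r_0^2)$, so the boundary term in the weak form of \eqref{WM} tends to zero with $r_0$.

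We also have $\partial^\alpha u\cdot\partial_\alpha u=2R^{-2}+O(r^{-5/4})$, and the spacetime gradient of $r$ is $e^{-t}N+O(r)$. For a test vector field $Y$ this gives
$$T({\rm grad}\,r,Y)=-e^{-t}R^{-2}\eta(N,Y)+O(r^{-5/4}).$$
The flux of $T(\cdot,Y)$ through the tube therefore converges to
$$-\int e^t\int_{S^2}\eta\big(\Lambda(t)(0,n),Y(\xi(t))\big)\,dn\,dt=0.$$
Off the curve $T$ is divergence free, since $u$ is a classical solution there. Hence $u$ is conservative.

{\em Proof of} (a). We have $|\Lambda-I|=|e^\beta-I|\le C\ve e^{-\delta t}$. Since $\dot\xi=e^t\Lambda e_0$, the quantity $1+\xi^0(t)$ is comparable to $e^t$, and $|\dot\zeta|\le C\ve e^{-\delta t}$ at time $\xi^0(t)$.

{\em Proof of} (b). Let $(x^0,x)=\Phi(t,r,n)$ with $t\ge t_0$. Then $1+x^0\le Ce^t(1+r)$, and by \eqref{sob}
$$|u-\Lambda n|\le C|\psi-(1-\kappa)m|\le C\ve e^{-\delta t}(1+r)^{-3/4}\le C\ve(1+x^0)^{-3/4}.$$
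Let $s=\xi^0(t)$ be the retarded time. Then $\Lambda n$ is the direction of the vector $x-\zeta(s)$, which has length $x^0-s$. Consequently
$$\Big|\Lambda n-\frac{x-\zeta(x^0)}{|x-\zeta(x^0)|}\Big|\le\frac2{x^0-s}\int_s^{x^0}|\dot\zeta|\le\frac{C\ve}{1+x^0}.$$
In the exterior region the second estimate holds with $\Lambda=I$, $s=x^0-|x|$, and $\zeta=0$ for negative times. The first is replaced by $|w_\ext|\le C\ve/R$, which suffices because $R\ge1$ and $x^0\le R+2$ on the support of $w_\ext$.

{\em Proof of} (c). Let $y(x^0,R)\in\cK$ solve the free radial wave equation $\partial_0^2y=R^{-1}\partial_R^2(Ry)$ with data $(y_0,y_1)=(\Pi_0\Pi u_0,\Pi_0\Pi u_1)$. We regard $y$ as a function of $(t,r)$ through $x^0=e^t(1+r)-1$ and $R=e^tr$. Then $\cP_0y=0$ for $t\ge0$, and $y=0$ for large $t$.

Apply $\Pi_0$ to \eqref{conf} and integrate along the characteristics. This shows that $R(\Pi_0w_\ext-y)=O(\ve^2)$ in $C^7$ in the variables $\tau_\pm$. Since $F=\theta'\cT w_\ext+O(\ve^2)$, we get
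$$\Pi_0F=\cP_0(\theta y)+O(\ve^2)\quad\text{in }\cY^4.$$
On the other hand, Lemma \ref{nonlin} gives
$$\cP_0v=\cG(z)+(D+h)F+\cT Bv=\partial_tF+O(\ve^2)\quad\text{in }\cY^3.$$
Write $y|_{r=0}=X_{\Upsilon(t)}$; this vanishes for $t\le t_1$. We apply Proposition \ref{hyp}, with $\Omega=0$, to $\Pi_0v-\partial_t(\theta y)$ and find $|\Omega+\dot\Upsilon|_3\le C\ve^2$. Therefore
$$\Lambda(t)-I=-\int_t^\infty\Lambda\Omega\,dt'=-\Upsilon(t)+O(\ve^2e^{-\delta t}).$$
The spatial part of $\Upsilon e_0$ is $\frac3{8\pi}\int_{S^2}X_\Upsilon\,dn$. We integrate $\dot\xi=e^t\Lambda e_0$ and use $\delta>1$ together with $y(s,0)=\partial_s(sy_0(s))+sy_1(s)$. The result is
$$\zeta_\infty=-\frac3{8\pi}\int_0^\infty\int_{S^2}s\,y_1(s)\,dn\,ds+O(\ve^2).$$
Finally, $\int_{S^2}y_1\,dn=\int_{S^2}\Pi u_1\,dn$, because $\Pi p\in\cK$ for each constant vector $p$. Also $|u_1-\Pi u_1|=|u_1\cdot(n-u_0)|\le C\ve^2$. This proves (c).\hfill$\Box$

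\begin{remark}\label{uniq}\rm
Let $\hat u$ be another solution which equals $u_\ext$ for $x^0-|x|\le2$. Suppose that for $t\ge t_0$ it has the form $(\hat w+\sigma(\hat w)n)\circ\hat\Phi^{-1}$, with $\hat w=\hat\psi+\kappa m(\hat\beta)$ and a frame $\hat\Omega$ vanishing for $t\le t_1$. Suppose also that the associated quadruple, continued by $(\partial_t\tilde w,\tilde w,0,0)$ to $t\le t_1$, lies in $\cZ^5$ on every $M_T$ with $T<\infty$. Then $\hat u=u$ by Theorem \ref{forced}. No smallness or decay in $t$ is required of $\hat u$.
\end{remark}

\end{document}
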